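\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\pconf}{p_{\rm conf}}
\DeclareMathOperator{\lifespan}{LifeSpan}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\begin{center}
\Large\bf Critical exponent and sharp life-span\\
for semilinear wave equation with time-dependent critical damping
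\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\footnotesize{\bf Abstract.}
We study solutions with small, smooth, compactly supported data of
\[
\pa_t^2u-\Delta u+\frac{\mu}{1+t}\pa_tu=|u|^p,\qquad (x,t)\in\R^N\times(0,T).
\]
For every $N\in\N$ and $\mu\ge0$ we show that the critical exponent is
$p_c=\max\{p_F(N),p_0(N+\mu)\}$, where $p_F$ and $p_0$ are the Fujita and
Strauss exponents. Global existence is proved for all $p>p_c$ if $N\le7$, and
in a range containing $p_c<p<\frac{N+1}{N-3}$ if $N\ge8$. Some restriction on
large powers is necessary: for $p=3$ and $N\ge13$, arbitrarily small solutions
can blow up. For all $1<p\le p_c$ we obtain matching upper and lower bounds of
the lifespan. In particular, its logarithm has order $\ep^{-1/N}$ for data of
size $\ep$ when $p=p_F(N)=p_0(N+\mu)$. The main tool is an estimate, without
logarithmic loss, for the hypergeometric fundamental solution between dyadic
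regions of the light cone.
\end{quote}

\section{Introduction}

The subject of this paper is the initial value problem
\begin{equation}\label{ndw}
\begin{cases}
\pa_t^2u(x,t)-\Delta u(x,t)+\dfrac{\mu}{1+t}\pa_tu(x,t)=|u(x,t)|^p,
&(x,t)\in\R^N\times(0,T),\\
u(x,0)=\ep f(x),\quad \pa_tu(x,0)=\ep g(x),&x\in\R^N,
\end{cases}
\end{equation}
where $N\in\N$, $\mu\ge0$, $p>1$ and $\ep>0$ is small. The data
$f,g\in C_0^\infty(\R^N)$ are real-valued and supported in $\{|x|\le r_0\}$,
where $r_0\ge1$ is arbitrary. Our aim is to decide when the solution is global,
and to find the exact order of its lifespan when it is not.

We begin with the notion of solution.

\begin{definition}
Put $p_*=\max\{p+1,\frac{(N+1)(p-1)}2\}$. A solution on $[0,T)$ is a function
$u$ which vanishes for $|x|>r_0+t$, belongs to $L^{p_*}(\R^N\times(0,T'))$ for
every $T'<T$, and satisfies \eqref{ndw} in the sense of distributions. The
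supremum of such $T$ is denoted by $\lifespan(u_\ep)$.
\end{definition}

\begin{proposition}\label{prop:uni}
Solutions are unique, also locally in each backward light cone. They belong to
$C([0,T);H^1(\R^N))\cap C^1([0,T);L^2(\R^N))$.
\end{proposition}

The standard proof is recalled in Section \ref{sec:pre}. By the Sobolev
embedding, our lifespan is thus the lifespan of the energy solution when
$N\le2$ or $p\le\frac N{N-2}$.

\begin{definition}
Set $p_F(N)=1+\frac2N$ and $\gamma(z;p)=2+(z+1)p-(z-1)p^2$. For $z>1$ let
$p_0(z)$ be the positive zero of $\gamma(z;\cdot)$, and let $p_0(1)=\infty$. Put
\[
p_c=\max\{p_F(N),p_0(N+\mu)\},\qquad \mu_*=\frac{N^2+N+2}{N+2}.
\]
Then $p_0(N+\mu)-p_F(N)$ has the sign of $\mu_*-\mu$.
\end{definition}

For $\mu=0$ the critical exponent is $p_0(N)$; see John \cite{John},
Georgiev--Lindblad--Sogge \cite{GLS}, Tataru \cite{Tataru},
Yordanov--Zhang \cite{YZ}, Zhou \cite{Zhou} and the references there. At
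$p=p_0(N)$ the upper bound $\exp[C\ep^{-p(p-1)}]$ of the lifespan in high
dimensions is due to Takamura--Wakasa \cite{TW}. The matching lower bound was
proved by Lindblad--Sogge \cite{LS} for $N\le8$ and for radial data. It is
listed in \cite{LST} as open for $N\ge9$.

For $\mu>0$, blowup for $1<p\le p_c$ follows from the works of Wakasugi
\cite{Wakasugi}, D'Abbicco--Lucente--Reissig \cite{DLR},
Lai--Takamura--Wakasa \cite{LTW} and Ikeda--Sobajima \cite{IS}. The last paper
is our starting point. It treats $p_F(N)<p\le p_0(N+\mu)$ and $r_0<1$, and gives
upper bounds of the lifespan which lose a power of $\ep$ when
$p<p_0(N+\mu)$. These were improved by Tu--Lin \cite{TL1,TL2} and
Lai--Schiavone--Takamura \cite{LST}. Matching lower bounds are known for
$\mu=2$ and $N\le3$ \cite{KTW,IKTW,KS}.

It has been conjectured that small solutions are global for $p>p_c$
(see \cite{IS,LST,LWY}). This is known, in part with upper restrictions on $p$,
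in the following cases:
\[
\begin{cases}
N=1&\text{in \cite{DA21}},\\
N=2&\text{in the series beginning with \cite{LWY,HLY}},\\
N=3,\ \mu=2\text{ or }\mu\ge\frac{14}5&\text{in \cite{DLR,KS} and \cite{LY1,LY2}},\\
N\ge3,\ \mu\in(0,1)\cup(1,2)&\text{in \cite{HSZ,HLY}},\\
N\ge3,\ \mu\ge N+2&\text{in \cite{DA15}}.
\end{cases}
\]
Further results for large $\mu$ are in \cite{DA21}. Already for $N=3$, the
range $\mu\in\{1\}\cup(2,\frac{14}5)$ is stated to be open in \cite{LY2}.

To formulate the result, we put
\[
d=\begin{cases}N-1+\mu&\text{if }\mu<1\text{ and }g\not\equiv0,\\
N&\text{otherwise},\end{cases}
\qquad b=d-\frac{N-1+\mu}2 .
\]
The notation $A\lesssim B$ means $A\le CB$ with $C$ depending only on
$N,\mu,p,f,g$ and fixed auxiliary parameters, and $A\approx B$ means
$A\lesssim B\lesssim A$.

\begin{theorem}\label{main}
Let $N\in\N$ and $\mu\ge0$. The following hold for all sufficiently small
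$\ep>0$.

\noindent{\bf (i)} Let $p>p_c$. If $p$ is an even integer or
\begin{equation}\label{reg}
(N-1-2\lfloor p\rfloor)(p-1)<4,
\end{equation}
then $\lifespan(u_\ep)=\infty$.

\noindent{\bf (ii)} Let $p=p_c$, $f,g\ge0$ and $f+g\not\equiv0$. Then
\[
\log\lifespan(u_\ep)\approx
\begin{cases}
\ep^{-p(p-1)}&\text{if }\mu<\mu_*,\\
\ep^{-(p-1)/2}&\text{if }\mu=\mu_*,\\
\ep^{-(p-1)}&\text{if }\mu>\mu_*.
\end{cases}
\]
{\bf (iii)} Let $1<p<p_c$, $f,g\ge0$ and $f+g\not\equiv0$. Then
\[
\lifespan(u_\ep)\approx
\begin{cases}
\ep^{-\frac{2p(p-1)}{\gamma(N+\mu;p)}}&\text{if }pb>1,\\
(\ep^p|\log\ep|)^{-\frac{2(p-1)}{\gamma(N+\mu;p)}}&\text{if }pb=1,\\
\ep^{-\frac{p-1}{2-d(p-1)}}&\text{if }pb<1,
\end{cases}
\]
except when $N=\mu=1$, $g\not\equiv0$ and $p\le2$. In that case the order is
$(\ep|\log\ep|)^{-\frac{p-1}{3-p}}$ for $p<2$, and
$\ep^{-1}|\log\ep|^{-3/2}$ for $p=2$.

The lower bounds in {\bf (ii)} and {\bf (iii)} hold without the sign conditions.
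\end{theorem}

Condition \eqref{reg} holds for every $p>1$ if $N\le7$. For $N\ge8$ it holds
for $p<\frac{N+1}{N-3}$, which covers all energy-subcritical and
energy-critical powers, and for $p\ge\frac N2$. It cannot simply be dropped.

\begin{theorem}\label{counter}
Let $\mu\ge0$ and let $p\ge3$ be an odd integer with $(N-5-2p)(p-1)\ge4$; for
example, $p=3$ and $N\ge13$. Then there are $f,g\in C_0^\infty(\R^N)$ such that
$\lifespan(u_\ep)\le1$ for all sufficiently small $\ep>0$.
\end{theorem}

\begin{remark}
Theorem \ref{main} proves the conjectures on the critical exponent and on the
lifespan stated in \cite{LST}, with the proviso on large $p$ just explained.
It also determines the lifespan for $pb=1$ and for $(\mu,p)=(\mu_*,p_c)$, where
a different behavior was expected in \cite{LST} but no formula was proposed.
For $N=2$ the latter case is due to \cite{IKTW}. For $\mu=0$ we obtain the
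missing lower bound in dimensions $N\ge9$.
\end{remark}

\begin{remark}
The upper bounds in {\bf (iii)} with $pb\ne1$, and in {\bf (ii)} with
$\mu<\mu_*$, are essentially known \cite{IS,TL1,TL2,LST}. They are included
because one argument gives all the upper bounds.
\end{remark}

\begin{remark}
For $N\ge8$ we do not decide the powers $p\ge\frac{N+1}{N-3}$ covered by
neither theorem. The blowup in Theorem \ref{counter} is a local phenomenon: a
singularity created at a zero of $u$ focuses at the origin. Compare
Tao \cite{Tao}, who obtained blowup for systems with bounded smooth
nonlinearity in high dimensions.
\end{remark}

Section 2 is devoted to the linear equation. The weights there go back to
\cite{John,GLS}, and the passage to hyperbolic space is taken from
\cite{Tataru}. The new point is Proposition \ref{prop:block}, which holds for
every $\mu$ and has no logarithmic loss. Section 3 contains the existence
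statements. In Section 4 we prove the upper bounds and Theorem \ref{counter}.
There we use the Radon transform as in \cite{YZ}, and we compare a lower bound
of the nonlinear term with a scale-invariant upper bound as in \cite{ISW}.

\section{Fundamental solution of linear damped wave equation}

From now on we write $t$ in place of $1+t$, so that the data are given at
$t=1$. Put $n=\frac{N-1}2$, $a=\frac\mu2$, $\Box=\pa_t^2-\Delta$ and $v=t^au$.
Then \eqref{ndw} becomes
\begin{equation}\label{eq:v}
\cL v:=\Box v+\frac{a(1-a)}{t^2}v=t^{-a(p-1)}|v|^p,\qquad
(v,\pa_tv)|_{t=1}=\ep(f,g+af).
\end{equation}
The letters $U,V,W,U',V'$ denote dyadic numbers $1,2,4,\dots$.

\begin{definition}
Set
\[
\nu=\frac{N-|1-\mu|}2,\quad \beta=\frac1p-\nu,\quad
\kappa=(n+a)(p-1)-1,\quad
\delta=\frac1p-\kappa=\frac{\gamma(N+\mu;p)}{2p}.
\]
For $z\ge1$ let $k(z)=z^{-\nu}$ if $\mu\ne1$, and $k(z)=z^{-\nu}\log(2z)$ if
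$\mu=1$. Let $h=k$ if $g\not\equiv0$, and $h(z)=z^{-(N+1-\mu)/2}$ if
$g\equiv0$. Finally, for $T\ge1$ put
\[
\Lambda(T)=\Big(\sum_{U\le T}Uh(U)^p\Big)^{1/p},\qquad
\theta=\delta+(p-1)\Big(\frac1p-b\Big)_+=\max\{\delta,\,2-d(p-1)\}.
\]
\end{definition}

Note that $b\ge\nu$, and that $h(z)=z^{-b}$ apart from the logarithm for
$\mu=1$. Hence $\Lambda(T)$ is comparable to $T^{(1/p-b)_+}$ times a nonnegative
power of $\log(2T)$. If $\beta<0$, then $\Lambda\approx1$ and $\theta=\delta$.
If $\mu>1$, then $h=k$ and $b=\nu$.

\begin{lemma}\label{lem:arith}
{\bf (i)} $\theta$ has the sign of $p_c-p$.
{\bf (ii)} If $p<p_c$, then $\delta+(1-pb)_+>\beta_+$.
{\bf (iii)} If $p\ge p_c$, then $\beta<0$ or $\mu>1$. If $p=p_c$, then $\beta$
has the sign of $\mu-\mu_*$.
\end{lemma}

\begin{proof}
If $\mu\le1$ and $\beta\ge0$, then $\nu=n+a$ and
$\delta-\beta=2\nu+(1-p\nu)>0$. Thus $p<p_c$ and all assertions hold.
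Otherwise $\beta<0$ or $\mu>1$. Then $\theta=\max\{\delta,2-N(p-1)\}$ and
$\delta+(1-pb)_+-\beta_+=\theta$, which gives {\bf (i)} and {\bf (ii)}.
Let $p=p_c$. If $\beta<0$, then $\delta=0>2-N(p-1)$, so $\mu<\mu_*$. If
$\beta\ge0$, then $\mu>1$, $p=p_F(N)$ and $\beta=(\mu-\mu_*)/2$.
\end{proof}

\subsection{Representation by hypergeometric functions}

For $X=(x,t)$ and $Y=(y,s)$ write $Y\prec X$ if $|x-y|\le t-s$, and put
\[
Q=(t-s)^2-|x-y|^2,\qquad \zeta=\frac{Q}{4ts}.
\]
Let $\chi_+^\lambda(z)=z_+^\lambda/\Gamma(\lambda+1)$, continued analytically in
$\lambda$. Recall (see \cite[Section 17.4]{Hor}) the Riesz distributions
$Z_{j+1}=(2\pi^n4^jj!)^{-1}\chi_+^{j-n}(Q)$, $j\ge0$, supported in
$\{Y\prec X\}$. The retarded fundamental solution of $\Box$ is $Z_1$, and for
$j\ge1$,
\begin{equation}\label{riesz}
\Box Z_{j+1}=Z_j,\qquad 2j\,\pa_tZ_{j+1}=(t-s)Z_j,\qquad QZ_j=4j(j-n)Z_{j+1}.
\end{equation}
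Let $E(X,Y)$ be the retarded fundamental solution of $\cL$. We write $EF$ for
the solution of $\cL v=F$ with zero data at $t=1$. Hypergeometric formulas for
$E$ are well known (see e.g.\ \cite{Pal}); we derive the form that we need.
We use \cite[Chapters 14, 15]{NIST} for special functions and set
$\mathbf F(A,B;C;z)={}_2F_1(A,B;C;z)/\Gamma(C)$.

\begin{lemma}\label{lem:kernel}
{\bf (i)} There is a polynomial $\Pi$, with $\Pi=0$ if $N=1$, such that
$E-\Pi(\zeta)Z_1$ is a function which is $O((ts)^{-n})$ as long as $\zeta$ is
bounded.

\noindent{\bf (ii)} If $Y\prec X$ and $\zeta\gtrsim1$, then
\[
|E|\lesssim(ts)^{-n}k(1+\zeta),\qquad
\big|(aE-\pa_sE)|_{s=1}\big|\lesssim t^{-n}\zeta^{-(N+1-\mu)/2}.
\]
{\bf (iii)} For $N=1$ and $Y\prec X$ we have $E=\frac12P$ and
$(aE-\pa_sE)|_{s=1}=\frac12P_1$ in the interior of the cone, where
\[
P(\zeta)={}_2F_1(a,1-a;1;-\zeta),\qquad
P_1=aP+\Big(\zeta+\frac{t-1}{2t}\Big)P' .
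\]
One has $P>0$ and $P_1\ge0$. Moreover, for every $N$,
$P(\zeta)\approx(1+\zeta)^nk(1+\zeta)$. If $\mu>0$, then
$P_1\approx\zeta^{a-1}$ for large $\zeta$.
\end{lemma}

\begin{proof}
By \eqref{riesz}, with $Z_0$ the Dirac mass at $Y$,
\[
\cL\big((ts)^{-j}Z_{j+1}\big)
=s^{1-j}t^{-j-1}Z_j+(j+a)(j+1-a)s^{-j}t^{-j-2}Z_{j+1}.
\]
Hence $\cL$ applied to the series
\begin{equation}\label{series}
\sum_{j\ge0}(-1)^j(a)_j(1-a)_j(ts)^{-j}Z_{j+1}
\end{equation}
telescopes to $Z_0$. The tail of \eqref{series} converges locally in $C^2$ where
$\zeta<1$. For $t>s$ and $0<\zeta<1$ its sum is
\[
\frac{(4ts)^{-n}}{2\pi^n}\Psi(\zeta),\qquad
\Psi(\zeta)=\zeta^{-n}\mathbf F(a,1-a;1-n;-\zeta).
\]
This function is analytic in the whole open cone, so it solves the equation
there. Together with \eqref{series} it therefore gives $E$. The terms of
\eqref{series} with $j<n$ are constant multiples of $\zeta^jZ_1$, by the last
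identity in \eqref{riesz}. The rest of $E$ is $(ts)^{-n}$ times a locally
bounded function of $\zeta\ge0$. This proves {\bf (i)}.

The hypergeometric equation has exponents $a$ and $1-a$ at infinity, and
$\nu=n+\min\{a,1-a\}$. Thus $|\Psi|+\zeta|\Psi'|\lesssim k(\zeta)$ for
$\zeta\ge1$. Since $-\pa_s\zeta|_{s=1}=\zeta+\frac{t-1}{2t}$, the function
$(aE-\pa_sE)|_{s=1}$ is a constant multiple of $t^{-n}$ times
\begin{equation}\label{contig}
(a+n)\Psi+\zeta\Psi'+\tfrac{t-1}{2t}\Psi'
=a\zeta^{-n}\mathbf F(a+1,1-a;1-n;-\zeta)+\tfrac{t-1}{2t}\Psi'.
\end{equation}
Both terms on the right are $O(\zeta^{a-1-n})$, which proves {\bf (ii)}.

With $z=1+2\zeta$, Laplace's integral for the Legendre function gives
\[
z^aP=\frac1\pi\int_0^\pi\big(1+\sqrt{1-z^{-2}}\cos\vartheta\big)^{-a}d\vartheta>0 .
\]
The integral is an even convex function of $\sqrt{1-z^{-2}}$, hence
nondecreasing in $z\ge1$. This means $aP+(\zeta+\frac12)P'\ge0$, and $P_1\ge0$
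follows whatever the sign of $P'$. As $\zeta\to\infty$, $P$ is asymptotic to a
positive multiple of $\zeta^{-\min\{a,1-a\}}$, or of $\zeta^{-1/2}\log\zeta$ if
$a=\frac12$. For $a>0$ and $n=0$, the first term on the right of \eqref{contig}
is asymptotic to $\Gamma(2a)\Gamma(a)^{-2}\zeta^{a-1}$, and the second is of
lower order.
\end{proof}

\subsection{Estimates between dyadic regions}

Solutions are supported in $\mathcal Q=\{t\ge1,\ |x|\le t+r_0-1\}$. Put
$t_\pm=t+r_0\pm|x|$ and $s_\pm=s+r_0\pm|y|$. For $U\le V$ define
\begin{gather*}
\Omega_{U,V}=\{X\in\mathcal Q\;;\;U\le t_-<2U,\ V\le t_+<2V\},\\
\|F\|_{q,U,V}=(UV^N)^{-1/q}\|F\|_{L^q(\Omega_{U,V})}.
\end{gather*}
These regions partition $\mathcal Q$. We have $|\Omega_{U,V}|\lesssim UV^N$, and
$t\approx V$ on $\Omega_{U,V}$. Set $\pconf=\frac{N+3}{N-1}$, with
$\pconf=\infty$ if $N=1$. Then $p_c<\pconf$ for $N\ge2$.

\begin{proposition}\label{prop:block}
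Let $1<p<\pconf$ and let $q>p+1$ be sufficiently close to $p+1$. Put $r=q/p$ and
$\eta=n(p-1)/q$, and set $k(z)=z^{-\eta}$ for $0<z<1$. If $F$ vanishes outside
$\Omega_{U',V'}$, then $EF=0$ on $\Omega_{U,V}$ unless $U'\le U$ and $V'\le V$,
and
\begin{equation}\label{block}
\|EF\|_{q,U,V}\lesssim B\,k(U/V')\|F\|_{r,U',V'},\qquad B=V^{-n}U'V'^{\,n+1}.
\end{equation}
\end{proposition}

\begin{proof}
If $Y\prec X$, then $s_\pm\le t_\pm$, which gives the first assertion. Let
$X\in\Omega_{U,V}$ and $Y\in\Omega_{U',V'}$, with $U'\le U$ and $V'\le V$.
Writing $x=|x|\omega$ and $y=|y|\omega'$, we have
\begin{equation}\label{Q}
(t_--s_+)(t_+-s_-)\le Q=(t_--s_-)(t_+-s_+)-|x||y||\omega-\omega'|^2\le4UV.
\end{equation}
Below, operator norms refer to the normalized norms on these two regions.

{\it Step 1: the case $U\ge4V'$.} By \eqref{Q}, $Y\prec X$ and
$\zeta\approx U/V'$. Lemma \ref{lem:kernel} {\bf (ii)} gives
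$|EF|\lesssim(VV')^{-n}k(U/V')\,U'V'^N\|F\|_{1,U',V'}$, and \eqref{block}
follows. From now on $U\le2V'$. Then $\zeta\lesssim1$ and
$k(U/V')\approx(V'/U)^\eta$.

{\it Step 2: bounded kernels.} We claim that an operator with kernel bounded by
$(UV)^{-n}1_{Y\prec X}$ has norm
\begin{equation}\label{schur}
\lesssim B\,(V'/U)^{n(1/r_1-1/r_2)}\quad\text{from }L^{r_1}\text{ to }L^{r_2},
\qquad 1\le r_1\le r_2\le\infty.
\end{equation}
If $V'>8U$, then $|x|\approx V$ and $|y|\approx V'$, so by \eqref{Q} the
relation $Y\prec X$ forces $|\omega-\omega'|^2\lesssim U/V'$. Hence the sections
of $\{Y\prec X\}$ at fixed $X$ and at fixed $Y$ have normalized measure
$\lesssim(U/V')^n$. This is trivially true also for $V'\le8U$. Young's inequality
for integral operators bounds the norm by
$(UV)^{-n}U'V'^N(U/V')^{n(1-1/r_1+1/r_2)}$, which is \eqref{schur}.

Since $n(1/r-1/q)=\eta$ and $(ts)^{-n}\lesssim(UV)^{-n}$, this settles the part
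$E-\Pi(\zeta)Z_1$. In particular we may assume $N\ge2$.

{\it Step 3: removal of $\Pi$.} We have
\[
4\zeta=\frac{t_+t_-}{t}\cdot\frac1s+\frac1t\cdot\frac{s_+s_-}{s}
-2\,\frac{t+r_0}{t}\cdot\frac{s+r_0}{s}+2\,\frac xt\cdot\frac ys .
\]
Each term is a function of $X$ times a function of $Y$, and the product of their
suprema is $\lesssim1$ because $U\le2V'$ and $U'\le V$. Thus multiplication of a
kernel by $\zeta$ increases the operator norm at most by a constant factor. It
remains to prove \eqref{block} for the operator $\Box^{-1}$ with kernel $Z_1$.

{\it Step 4: decomposition of $\Box^{-1}$.} Write $(x,t+r_0)=e^\tau\xi$, where
$\xi$ lies on the unit hyperboloid $\mathbb H^N$. Then $e^{2\tau}=t_+t_-$ and
$dX=e^{(N+1)\tau}d\tau d\xi$. Moreover
$\Box=e^{-(n+2)\tau}(\pa_\tau^2+L)e^{n\tau}$, where
$L=-\Delta_{\mathbb H^N}-n^2$ is nonnegative on $L^2(\mathbb H^N)$. Therefore
\begin{equation}\label{duh}
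(\Box^{-1}F)(e^\tau\cdot)=\int_{-\infty}^\tau e^{-n\tau+(n+2)\tau'}
S(\tau-\tau')F(e^{\tau'}\cdot)\,d\tau',\qquad
S(\sigma)=\frac{\sin(\sigma\sqrt L)}{\sqrt L}.
\end{equation}
The spectral theorem gives $\|S(\sigma)-S(\sigma')\|_{2\to2}\le|\sigma-\sigma'|$.
Since $Q=2e^{\tau+\tau'}z$ with $z=\cosh\sigma-\cosh\dist(\xi,\xi')$ and
$\sigma=\tau-\tau'$, the formula for $Z_1$ shows that $S(\sigma)$ has kernel
$c_N\chi_+^{-n}(z)$.

Fix $\varphi\in C_0^\infty((0,\frac12))$ with integral $1$. For $\ell\ge0$ define
\[
S_\ell(\sigma)=\int\varphi(\lambda)S(\sigma_{\ell,\lambda})\,d\lambda,\qquad
\cosh\sigma_{\ell,\lambda}-1=(1-2^{-\ell}\lambda)(\cosh\sigma-1).
\]
The derivative of $\log(\cosh\sigma-1)$ is $\coth(\sigma/2)$, so
$0\le\sigma-\sigma_{\ell,\lambda}\lesssim2^{-\ell}\min\{\sigma,1\}$. The kernel
of $S_\ell(\sigma)$ is $c_Nw^{-n}(\varphi*\chi_+^{-n})(z/w)$ with
$w=2^{-\ell}(\cosh\sigma-1)$. Here $\varphi*\chi_+^{-n}$ is a bounded function
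which vanishes on $(-\infty,0]$. Thus
\[
S=1_{\sigma>1}S_0+\sum_{\ell\ge0}A_\ell,\qquad A_0=1_{\sigma\le1}S_0,\quad
A_\ell=S_\ell-S_{\ell-1}\quad(\ell\ge1),
\]
where
\begin{equation}\label{pieces}
\|A_\ell(\sigma)\|_{2\to2}\lesssim2^{-\ell}\min\{\sigma,1\},\qquad
|A_\ell(\sigma)(\xi,\xi')|\lesssim
\frac{2^{n\ell}\,1_{\dist(\xi,\xi')\le\sigma}}{(\cosh\sigma-1)^n}.
\end{equation}
Inserted in \eqref{duh}, the term $1_{\sigma>1}S_0$ gives a kernel which, with
respect to $dY$, is $\lesssim e^{-2n\tau}1_{Y\prec X}\approx(UV)^{-n}1_{Y\prec X}$.
It is covered by Step 2. Let $T_\ell$ be the operator \eqref{duh} with $S$
replaced by $A_\ell$.

{\it Step 5: estimates of $T_\ell$.} First we show
\begin{equation}\label{inf}
\|T_\ell\|_{L^\infty\to L^\infty}\lesssim2^{n\ell}B.
\end{equation}
For the part $\sigma>1$ this follows from \eqref{pieces} and \eqref{schur} as
above. The part $\sigma\le1$ occurs only if $U\approx U'$ and $V\approx V'$. By
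\eqref{pieces} its norm is
$\lesssim2^{n\ell}e^{2\tau}\int_0^1\sigma^{N-2n}d\sigma\approx2^{n\ell}UV\approx2^{n\ell}B$.

Next let $q_1=p+1$, $\eta_1=n(p-1)/q_1$ and $\varsigma=2/q_1-\eta_1$. The
assumption $p<\pconf$ says that $n(p-1)<2$, that is, $\varsigma>0$.
Interpolation in \eqref{pieces} yields
\[
\|A_\ell(\sigma)\|_{q_1'\to q_1}\lesssim2^{-\varsigma\ell}m(\sigma),\qquad
m(\sigma)=\min\{\sigma,1\}^{2/q_1}(\cosh\sigma-1)^{-\eta_1}.
\]
Near $0$ the function $m^{q_1/2}\approx\sigma^{1-n(p-1)}$ is integrable. The
variables $\tau,\tau'$ range over intervals of length $\log2$, on which
$e^{2\tau}\approx UV$ and $e^{2\tau'}\approx U'V'$. So the $L^{q_1/2}$ norm of
$m$ over the range of $\sigma$ is $\lesssim(U'V'/UV)^{\eta_1/2}$. Young's
inequality in $\tau$ now gives
\[
\|T_\ell F\|_{L^{q_1}(\Omega_{U,V})}\lesssim2^{-\varsigma\ell}
(UV)^{N/q_1-n}(U'V')^{1/q_1}\|F\|_{L^{q_1'}(\Omega_{U',V'})}.
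\]
In the normalized norms this reads
$\|T_\ell\|_{L^{q_1'}\to L^{q_1}}\lesssim2^{-\varsigma\ell}B(V'/U)^{\eta_1}$.
Interpolating with \eqref{inf} at $\vartheta=q_1/q$, we obtain
\[
\|T_\ell\|_{L^r\to L^q}\lesssim
2^{-(\vartheta\varsigma-(1-\vartheta)n)\ell}B\,(V'/U)^\eta .
\]
For $q$ close to $q_1$ this is summable in $\ell$.
\end{proof}

We will use that
\begin{equation}\label{eta}
\eta<\max\{1/p,\kappa\}.
\end{equation}
For $N=1$ we have $\eta=0$. For $N\ge2$ we have
$\eta<\frac{n(p-1)}{p+1}\le\frac{1+\kappa}{p+1}$, and the last number is a convex
combination of $1/p$ and $\kappa$. The strict inequality, which is needed when
$\mu=0$ and $p=p_0(N)$, is the reason for taking $q>p+1$.

\section{Proof of existence and lower estimates for lifespan}

\subsection{Preliminaries}\label{sec:pre}

\begin{proof}[Proof of Proposition \ref{prop:uni}]
Let $\bar q=\min\{p,\pconf\}+1$. For $w$ supported in a fixed compact set,
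Strichartz's inequality \cite{Str} (the energy and Sobolev inequalities if
$N=1$) gives, on a bounded interval $I$ with initial point $t_0$,
\[
\|w\|_{L^{\bar q}(\R^N\times I)}+\|(w,\pa_tw)\|_{C(I;H^{1/2}\times H^{-1/2})}
\lesssim\|(w,\pa_tw)(t_0)\|_{H^{1/2}\times H^{-1/2}}
+\|\Box w\|_{L^{\bar q'}(\R^N\times I)}.
\]
Let $w$ be the difference of two solutions of \eqref{eq:v}, or a difference
quotient in $x$ of one solution. Then $|\Box w|\le A|w|$, where $A$ is bounded
in $L^{\bar q/(\bar q-2)}$ because $(p-1)\bar q/(\bar q-2)=p_*$. On short
intervals the last term can be absorbed. In the first case we get $w=0$, and the
argument applies in a backward cone after restricting $\Box w$ to it. In the
second case we get $\nabla v\in L^{\bar q}$ and $\Box\nabla v\in L^{\bar q'}$.
Hence $(v,\pa_tv)$ is continuous with values in $H^{3/2}\times H^{1/2}$.
\end{proof}

Let $p<\pconf$, and take $q,r$ as in Proposition \ref{prop:block}, with $q$ so
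close to $p+1$ that $r\le2$ and $H^1(\R^N)\subset L^q(\R^N)$. Let
$2\le T\le\infty$. Functions on $\mathcal Q\cap\{t<T\}$ are extended by zero.

\begin{definition}
Put $\phi_U(v)=\sup_{V\ge U}V^n\|v\|_{q,U,V}$ and
\begin{align*}
\|v\|_\cX&=\sup_W\frac1{\Lambda(W)}\Big(\sum_{U\le W}U\phi_U(v)^p\Big)^{1/p},\\
\|F\|_\cY&=\sup_W\frac1{\Lambda(W)^p}\sum_{U\le W}U\sup_{V\ge U}
V^{n+1+\kappa}\|F\|_{r,U,V}.
\end{align*}
\end{definition}

Since $n+1+\kappa=np+a(p-1)$, H\"older's inequality gives
\begin{equation}\label{holder}
\big\|t^{-a(p-1)}|v|^{p-1}w\big\|_\cY\lesssim\|v\|_\cX^{p-1}\|w\|_\cX.
\end{equation}

\begin{lemma}\label{lem:free}
If $\cL w=0$ and the data of $w$ are supported in $\{|x|\le r_0\}$, then
$\phi_U(w)\lesssim k(U)\|(w,\pa_tw)(1)\|_{H^1\times L^2}$. The solution $v_0$ of
$\cL v_0=0$ with data $(f,g+af)$ satisfies $\|v_0\|_\cX\lesssim1$.
\end{lemma}

\begin{proof}
Let $\varphi(t)$ be smooth, equal to $1$ near $t=1$ and to $0$ for $t\ge2$. Then
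$w=\varphi w-E(2\varphi'\pa_tw+\varphi''w)$. The energy inequality and
\eqref{block} give the first assertion, and also the second when
$g\not\equiv0$. Let $g\equiv0$. For large $U$ we have
$v_0=\int(aE-\pa_sE)|_{s=1}f(y)\,dy$ on $\Omega_{U,V}$, with $\zeta\approx U$ by
\eqref{Q}. Lemma \ref{lem:kernel} {\bf (ii)} gives $\phi_U(v_0)\lesssim h(U)$.
\end{proof}

\begin{lemma}\label{lem:duhamel}
We have $\|EF\|_\cX\lesssim M(T)\|F\|_\cY$, where
\[
M(T)=\begin{cases}
1&\text{if }p>p_c,\\
(\log T)^{1/p}&\text{if }p=p_c,\ \mu<\mu_*,\\
(\log T)^2&\text{if }p=p_c,\ \mu=\mu_*,\\
\log T&\text{if }p=p_c,\ \mu>\mu_*,\\
T^\delta\Lambda(T)^{p-1}&\text{if }p<p_c.
\end{cases}
\]
\end{lemma}

\begin{proof}
Let $\|F\|_\cY=1$. Only dyadic numbers $\lesssim T$ occur. We apply \eqref{block}
and sum first over $U'\le\min\{U,V'\}$. This gives
$U^{1/p}\phi_U(EF)\lesssim I_U+J_U$ with
\begin{align*}
I_U&=\sum_{V'\le U}V'^{\,\delta}\Lambda(V')^p\,(U/V')^{1/p}k(U/V'),\\
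J_U&=U^\delta\Lambda(U)^p\sum_{U<V'\lesssim T}(V'/U)^{\eta-\kappa}.
\end{align*}
We must bound the $\ell^p(U\le W)$ norms of these sequences by a multiple of
$M(T)\Lambda(W)$.

If $\eta<\kappa$, then $J_U\lesssim U^\delta\Lambda(U)^p\lesssim I_U$. Otherwise
\eqref{eta} gives $\kappa\le\eta<1/p$, so $\delta>0$ and $p<p_c$. Choosing
$\eta<\eta'<1/p$, we get $J_U\lesssim T^\delta\Lambda(U)^p(U/T)^{1/p-\eta'}$,
which is acceptable. It remains to treat $I_U$.

{\it Case $p<p_c$.} For $V'\le U$ we have
$\Lambda(V')^p\lesssim(V'/U)^{(1-pb)_+}\Lambda(U)^p$. By Lemma \ref{lem:arith}
{\bf (ii)}, the sum $I_U$ is $\lesssim U^\delta\Lambda(U)^p$, and the norm of
this sequence is $\lesssim W^\delta\Lambda(W)^p$. Since $\theta>0$, we have
$W^\delta\Lambda(W)^{p-1}\lesssim M(T)$.

{\it Case $p\ge p_c$, $\beta<0$.} Here $\Lambda\approx1$, $\delta=\theta$ and
$\sum_UU^{1/p}k(U)<\infty$. By Young's inequality the norm is
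$\lesssim(\sum_{V'\le W}V'^{\,p\theta})^{1/p}$.

{\it Case $p\ge p_c$, $\beta=0$.} By Lemma \ref{lem:arith} {\bf (iii)}, $\mu>1$.
Hence $\Lambda(W)^p\approx\log(2W)$ and $\delta=\theta$. The norm is
$\lesssim\Lambda(W)\sum_{V'\le W}V'^{\,\theta}\log(2V')$.

{\it Case $p\ge p_c$, $\beta>0$.} Again $\mu>1$, and $\Lambda(W)\approx W^\beta$.
Thus $I_U\approx U^\beta\sum_{V'\le U}V'^{\,\theta}$, and the norm is
$\lesssim\Lambda(W)\sum_{V'\le W}V'^{\,\theta}$.

In the last three cases the sums are bounded if $\theta<0$. If $\theta=0$, they
give the factors $(\log T)^{1/p}$, $(\log T)^2$ and $\log T$, respectively.
Lemma \ref{lem:arith} completes the proof.
\end{proof}

\subsection{Proof of existence in Theorem \ref{main} for $p<\pconf$}

By \eqref{holder} and Lemmas \ref{lem:free} and \ref{lem:duhamel}, the map
$v\mapsto\ep v_0+E(t^{-a(p-1)}|v|^p)$ is a contraction on a ball
$\{\|v\|_\cX\le C\ep\}$ provided that
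\begin{equation}\label{cond}
\ep^{p-1}M(T)\le c
\end{equation}
with a small constant $c>0$. The fixed point is a solution, since $q>p+1=p_*$.
If $p>p_c$, we may take $T=\infty$. If $p=p_c$, then \eqref{cond} gives the lower
bounds in {\bf (ii)}. If $p<p_c$, then
\begin{equation}\label{Msub}
M(T)\approx\begin{cases}
T^\delta&\text{if }pb>1,\\
T^\delta(\log T)^{(p-1)/p}&\text{if }pb=1,\\
T^{2-d(p-1)}&\text{if }pb<1,
\end{cases}
\end{equation}
with an extra factor $(\log T)^{p-1}$ when $N=\mu=1$, $g\not\equiv0$ and $p\le2$.
Solving \eqref{cond} for $T$ gives the lower bounds in {\bf (iii)}.\qed

\subsection{Proof of Theorem \ref{main} (i) for $p\ge\pconf$}

Here $N\ge2$. Assume \eqref{reg} and let $m=\lfloor p\rfloor$. Take
$p_1\in(p_c,\pconf)$, and let $q,r,\cX,\cY$ be the objects attached to $p_1$ and
$T=\infty$. Put $\tilde q=q(p-1)/(p_1-1)$, so that $\tilde q\ge\max\{q,p_*\}$.
As $p_1\to\pconf$ and $q\to\pconf+1$, we have $(N+1)/q\to n$ and
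$\tilde q\to p_*$. By \eqref{reg} and $a+\nu\ge n>0$, we can therefore arrange that
\begin{equation}\label{choice}
\frac1q-\frac1{\tilde q}<\frac m{N+1},\qquad \frac Nq<n,\qquad
\frac{N+1}q<n+a+\min\Big\{\frac1{p_1},\nu\Big\}.
\end{equation}
We have $\phi_U(v)\lesssim U^{-\min\{1/p_1,\nu\}}\log(2U)\|v\|_\cX$. So the last
two inequalities give
\begin{equation}\label{unif}
\|t^{-a}v\|_{L^q(\Omega_{U,V})}\lesssim\|v\|_\cX\qquad\text{for all }U\le V.
\end{equation}

Let $D=(D_0,\nabla_x)$ with $D_0=t\pa_t+x\cdot\nabla_x$, and put
$\|v\|_{\cX^m}=\sum_{|\alpha|\le m}\|D^\alpha v\|_\cX$. The operator $\cL$
commutes with $\nabla_x$, and $\cL D_0=(D_0+2)\cL$. Since
$\pa_t=t^{-1}(D_0-x\cdot\nabla_x)$, the fields $D$ control all space-time
derivatives of the same order in $\mathcal Q$.

Let $\mathcal N$ be smooth with $|\mathcal N^{(i)}(z)|\lesssim|z|^{p-i}$ for
$0\le i\le m$, and put $F(v)=t^{-a(p-1)}\mathcal N(v)$. We claim that, for
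smooth $v,w$ supported in $\mathcal Q$ and $|\alpha|\le m$,
\begin{equation}\label{moser}
\|D^\alpha F(v)\|_\cY\lesssim\|v\|_{\cX^m}^p,\qquad
\|F(v)-F(w)\|_\cY\lesssim(\|v\|_{\cX^m}+\|w\|_{\cX^m})^{p-1}\|v-w\|_\cX.
\end{equation}
Indeed, $t^{-a}|D^\alpha F(v)|$ is bounded by a sum of products
$|t^{-a}v|^{p-j}\prod_{i=1}^j|t^{-a}D^{\alpha_i}v|$ with $j\le m$ and
$\sum|\alpha_i|\le m$. On a unit cube we estimate $t^{-a}v$ in $L^{\tilde q}$,
and $t^{-a}D^{\alpha_i}v$ in $L^{q_i}$, where
$\frac1{q_i}=\frac1{\tilde q}+\frac{|\alpha_i|}m(\frac1q-\frac1{\tilde q})$.
By \eqref{choice} and the Sobolev inequality, all these norms are bounded by the
$L^q$ norms of $t^{-a}D^{\alpha'}v$, $|\alpha'|\le m$, on the cube. The
reciprocal exponents add up to at most $\frac{p-1}{\tilde q}+\frac1q=\frac1r$.
Summing over the cubes that meet $\Omega_{U,V}$ and using $pr\ge q$, we get
\begin{gather*}
\|t^{-a}D^\alpha F(v)\|_{L^r(\Omega_{U,V})}\lesssim\Phi^p,\qquad
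\|t^{-a}v\|_{L^{\tilde q}(\Omega_{U,V})}\lesssim\Phi,\\
\Phi=\sum_{|\alpha'|\le m}\ \sum_{U'\approx U,\,V'\approx V}
\|t^{-a}D^{\alpha'}v\|_{L^q(\Omega_{U',V'})}.
\end{gather*}
By \eqref{unif}, $\Phi^{p-p_1}\lesssim\|v\|_{\cX^m}^{p-p_1}$. The remaining
factor $\Phi^{p_1}$ is summed exactly as in \eqref{holder} with exponent $p_1$.
This proves the first bound in \eqref{moser}. The second follows in the same way
from the $L^{\tilde q}$ bound.

Now take $\mathcal N(z)=|z|^p(1-\varphi(z/\lambda))$, where $\lambda>0$ and
$\varphi\in C_0^\infty(\R)$ equals $1$ near $0$. All constants are uniform in
$\lambda$. The iterates $w_0=0$, $w_{i+1}=\ep v_0+EF(w_i)$ are smooth. At $t=1$,
the equation expresses the derivatives of $w_{i+1}$ of order $\le m+1$ through
the data and the derivatives of $F(w_i)$ of order $\le m-1$. By induction they
are $O(\ep)$, uniformly in $i$. By Lemma \ref{lem:arith} {\bf (iii)}, replacing
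$h$ by $k$ changes $\Lambda$ only by a bounded factor. Hence Lemmas
\ref{lem:free} and \ref{lem:duhamel}, applied to $D^\alpha w_{i+1}$, give
\[
\|w_{i+1}\|_{\cX^m}\le C\ep+C\|w_i\|_{\cX^m}^p.
\]
For small $\ep$ the iterates are thus $O(\ep)$ in $\cX^m$, and they converge in
$\cX$ by \eqref{moser}. The limits are bounded locally in
$W^{1,q}\cap L^{\tilde q}$, uniformly in $\lambda$. By Rellich's theorem and
$\tilde q>p$, a sequence of them converges locally in $L^p$ as $\lambda\to0$.
Its limit is a global solution.

If $p$ is an even integer, we use the same argument with $\mathcal N(z)=z^p$ and
$m=N$. Then \eqref{choice} does not require \eqref{reg}, and only terms with
$j\le p$ occur.\qed

\section{Proof of blowup phenomena and upper estimates for lifespan}

\subsection{Preliminaries for the upper estimates}

Assume $f,g\ge0$ and $f+g\not\equiv0$. Let $v$ solve \eqref{eq:v} on $[1,T)$,
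where $T$ is finite and, as we may suppose, large. We work with the functional
\[
G(t)=t^{n(p-2)}\int_{\R^N}|v(x,t)|^p\,dx .
\]

\begin{lemma}\label{lem:upper}
If $2\le\lambda\le T/4$, then
$\int_\lambda^{2\lambda}G(t)\frac{dt}t\lesssim\lambda^{-p'\delta}$.
\end{lemma}

\begin{proof}
Let $0\le\varphi\in C_0^\infty((\frac12,4))$ equal $1$ on $[1,2]$. Test
\eqref{eq:v} with $\varphi(t/\lambda)^{2p'}$ and put
$J=\iint|v|^p\varphi(t/\lambda)^{2p'}dxdt$. H\"older's inequality gives
$\lambda^{-a(p-1)}J\lesssim\lambda^{-2+(N+1)/p'}J^{1/p}$. Hence
$\lambda^{n(p-2)-1}J\lesssim\lambda^{(n+a)p+1-2p'}=\lambda^{-p'\delta}$.
\end{proof}

\begin{lemma}\label{lem:lower}
There is $U_0=2^{j_0}$, independent of $\ep$, such that for almost every
$t\in(4U_0,T)$,
\begin{equation}\label{lower}
G(t)\gtrsim\sum_{U_0\le U\le t/4}U\Big(\ep h(U)
+\int_1^{U/8}k(U/s)s^{-\kappa}G(s)\frac{ds}s\Big)^p .
\end{equation}
\end{lemma}

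\begin{proof}
Fix $\omega\in S^{N-1}$ and let $\cR$ denote integration over the hyperplane
$x\cdot\omega=\rho$. Then $\cR v$ solves a one-dimensional linear equation, and
Lemma \ref{lem:kernel} {\bf (iii)} gives
\begin{align*}
2\cR v(\rho,t)={}&\ep\sum_\pm\cR f(\rho\pm(t-1))
+\ep\int_{|\rho-\rho'|<t-1}(P\,\cR g+P_1\cR f)\,d\rho'\\
&+\int_1^t\int_{|\rho-\rho'|<t-s}P\,s^{-a(p-1)}\cR(|v|^p)\,d\rho'ds .
\end{align*}
Every term is nonnegative. Take $U_0\ge32r_0$ large, $U_0\le U\le t/4$ and
$t-2U\le\rho\le t-U$. If $1\le s\le U/8$ and $|\rho'|\le s+r_0$, then
$t-s-|\rho-\rho'|\approx U$ and $t-s+|\rho-\rho'|\approx t$. Hence
$\zeta\approx U/s$ and $P\approx(U/s)^nk(U/s)$. Integrating in $\rho$, we obtain
\begin{equation}\label{cap}
\int_{x\cdot\omega\ge t-2U}v(x,t)\,dx\gtrsim U^{n+1}\Big(\ep h(U)
+\int_1^{U/8}k(U/s)s^{-\kappa}G(s)\frac{ds}s\Big).
\end{equation}
The term $\ep h(U)$ comes from $P\,\cR g$ if $g\not\equiv0$, and from $P_1\cR f$
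if $g\equiv0$ and $\mu>0$. If $g\equiv0$ and $\mu=0$, then $U^{n+1}h(U)=1$, and
it comes from $\cR f(\rho-t+1)$.

For $|x|\le t+r_0$, the set of $\omega$ with $x\cdot\omega\ge t-2U$ has measure
$\lesssim(U/t)^n$. So the average in $\omega$ of the left side of \eqref{cap} is
$\lesssim(U/t)^nm_U$, where $m_U=\int_{|x|\ge t-2U}|v|\,dx$. By H\"older's
inequality,
\[
U^{-1/p'}m_U\lesssim t^{2n/p'}\sum_{U'\le2U}(U'/U)^{1/p'}
\|v(t)\|_{L^p(\{U'\le t_-<2U'\})}.
\]
Young's inequality then gives
$\sum_UU^{1-p}m_U^p\lesssim t^{2n(p-1)}\|v(t)\|_{L^p}^p=t^{np}G(t)$.
Together with \eqref{cap}, this proves \eqref{lower}.
\end{proof}

\subsection{Upper bounds in Theorem \ref{main} for subcritical case $p<p_c$}

By \eqref{lower}, $G(t)\gtrsim\ep^p\Lambda(t)^p$. Lemma \ref{lem:upper} with
$\lambda=T/4$ yields $\ep^p\Lambda(T)^p\lesssim T^{-p'\delta}$, that is,
$\ep^{p-1}M(T)\lesssim1$. In view of \eqref{Msub}, this gives the upper bounds
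in {\bf (iii)}.\qed

\subsection{Upper bounds in Theorem \ref{main} for critical case $p=p_c$}

Put $G_j=\int_{2^j}^{2^{j+1}}G(t)\frac{dt}t$, and let $J$ be the largest integer
with $2^{J+2}\le T$. For $j_0+2\le j\le J$, the two lemmas give
\begin{equation}\label{disc}
\sum_{i=j_0}^{j-2}\Big(\ep2^{i/p}h(2^i)
+\sum_{l=1}^{i-4}2^{\beta(i-l)+\delta l}G_l\Big)^p
\lesssim G_j\lesssim2^{-p'\delta j}.
\end{equation}
By Lemma \ref{lem:arith} there are three cases.

If $\mu<\mu_*$, then $\delta=0$. Put $y_j=\ep^p+\sum_{l=j_0}^{j-6}G_l^p$. Keeping
the term $l=i-4$ of each inner sum, we get $y_j\lesssim G_j\lesssim1$.

If $\mu=\mu_*$, then $\beta=\delta=0$ and $h(z)=z^{-1/p}$. Put
$y_j=\ep+\sum_{l=1}^{j-4}G_l$. Then
$\sum_{i=j_0}^{j-2}y_i^p\lesssim G_j\lesssim1$.

If $\mu>\mu_*$, then $\beta>0$, $\delta=-(p-1)\beta$ and $h(z)=z^{\beta-1/p}$.
Put $y_j=\ep+\sum_{l=1}^{j-4}2^{-p\beta l}G_l$. The term $i=j-2$ gives
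$y_{j-2}^p\lesssim2^{-p\beta j}G_j\lesssim1$.

In each case $y_j$ is nondecreasing and $y_j\lesssim1$ for $j\le J-2$. Inserting
the lower bound of $G_l$ in the definition of $y$, we find
\[
y_{j+m+6}\gtrsim m^\iota y_j^p\qquad(j\ge j_0+2,\ m\ge1,\ j+m+6\le J),
\]
where $\iota=2$ if $\mu=\mu_*$ and $\iota=1$ otherwise. Thus $y$ doubles within
$Cy_j^{-(p-1)/\iota}$ steps after $j$, unless $J$ is reached first. We have
$y_{j_0+2}\ge y_*$, where $y_*=\ep^p$ in the first case and $y_*=\ep$ in the
others. Since $y$ is bounded,
\[
\log T\approx J\lesssim\sum_{i\ge0}(2^iy_*)^{-(p-1)/\iota}
\lesssim y_*^{-(p-1)/\iota}.
\]
These are the upper bounds in {\bf (ii)}, and Theorem \ref{main} is proved.\qed

\subsection{Proof of Theorem \ref{counter}}

We keep the initial time $t=1$ and write $\rho=|x|$. Choose radial data with
$f=1-\rho^2$ and $g=K$ for $\rho\le4$. For $\rho\le3$ and $1\le t\le2$, the
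solution of the linear damped equation with data $(f,g)$ is $1-\rho^2+y(t)$,
where $y''+\mu y'/t=-2N$, $y(1)=0$ and $y'(1)=K$. Fix $K$ so large that
$y'\ge2$ on $[1,2]$.

Let $\tilde u$ solve the problem with the smooth nonlinearity $\tilde u^p$ in
place of $|u|^p$. For small $\ep$, classical local theory shows that $\tilde u$
is smooth on $[1,2]$ and differs from the linear solution by $O(\ep^p(t-1))$.
Hence
\begin{equation}\label{ref}
\ep(1-\rho^2)\le\tilde u\le\ep\big(1-\rho^2+C(t-1)\big)
\qquad(\rho\le3,\ 1\le t\le2).
\end{equation}
Suppose that a solution $u$ exists beyond $t=2$. By Proposition \ref{prop:uni}
it is radial. Put $\xi=\rho+t-2$. In the cone $\{\xi\le0\}$ we have
$\tilde u\ge0$, and hence $u=\tilde u$ there. The function
$w=t^a\rho^n(u-\tilde u)$ has zero data and satisfies
\[
(\pa_t^2-\pa_\rho^2+\mathcal V)w=H:=t^a\rho^n(|u|^p-\tilde u^p),\qquad
\mathcal V=\frac{n(n-1)}{\rho^2}+\frac{a(1-a)}{t^2}.
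\]

Let $\Sigma=\{1\le t<2,\ 0\le\xi\le c_0\rho\}$ with a small $c_0\in(0,\frac12)$.
For $(\rho,t)\in\Sigma$, let $\cI F(\rho,t)$ be half the integral of $F$ over the
part of the backward characteristic triangle where $\xi'\ge0$. This part is a
compact subset of $\Sigma$. On it $\rho'\ge\rho/2+t-t'$, and its sections at
fixed $t'$ have length at most $\xi$. Therefore
$\cI|\mathcal V|\lesssim\xi/\rho$, and we fix $c_0$ so that
$\cI|\mathcal V|\le\frac14$ on $\Sigma$.

By d'Alembert's formula, $w=\cI(H-\mathcal Vw)$; in particular $w$ is continuous
on $\Sigma$. Hence $w=\mathcal JH$ with
$\mathcal J=\sum_{j\ge0}(-\cI\mathcal V)^j\cI$. If $F\ge0$, then $\cI F$ is
nondecreasing in the causal order. So
$|(\cI\mathcal V)^j\cI F|\le4^{-j}\cI F$, and
\[
\tfrac23\cI F\le\mathcal JF\le\tfrac43\cI F\qquad(F\ge0).
\]
Since $p$ is odd, $H=Aw+2t^a\rho^nu_-^p$, where $u_-=\max\{-u,0\}$ and
$A=(u^p-\tilde u^p)/(u-\tilde u)\ge0$ is continuous on $\Sigma$. Solving the
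Volterra equation $w=\mathcal J(Aw+2t^a\rho^nu_-^p)$ by iteration, we get
$w\ge0$, and so $H\ge0$. Consequently $H\ge t^a\rho^n\tilde u_-^p$.

For $(\rho,t)\in\Sigma$ with $\rho\le\frac12$, the domain of $\cI$ contains the
rectangle $1+\xi/4\le\rho'\le1+\xi/2$, $1\le t'\le1+c\xi$. If $c$ is small, then
$\tilde u\le-\ep\xi/4$ on this rectangle by \eqref{ref}. Thus
$w\ge\frac23\cI H\gtrsim\ep^p\xi^{p+2}$. Integrating over
$c_0\rho/2\le\xi\le c_0\rho$, we obtain
\[
\int_1^2\int_{\R^N}|u-\tilde u|^{p_*}dxdt
\gtrsim\ep^{pp_*}\int_0^{1/2}\rho^{N-(n-p-2)p_*}d\rho .
\]
The hypothesis says that $(n-p-2)(p-1)\ge2$, so $(n-p-2)p_*\ge N+1$ and the last
integral diverges. This contradicts $u\in L^{p_*}$.\qed

\begin{thebibliography}{99}
\small
\bibitem{DA15} M. D'Abbicco, {\it The threshold of effective damping for semilinear wave equations}, Math.\ Methods Appl.\ Sci.\ {\bf 38} (2015), 1032--1045.
\bibitem{DA21} M. D'Abbicco, {\it Small data solutions for the Euler--Poisson--Darboux equation with a power nonlinearity}, J.\ Differential Equations {\bf 286} (2021), 531--556.
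\bibitem{DLR} M. D'Abbicco, S. Lucente, M. Reissig, {\it A shift in the Strauss exponent for semilinear wave equations with a not effective damping}, J.\ Differential Equations {\bf 259} (2015), 5040--5073.
\bibitem{GLS} V. Georgiev, H. Lindblad, C.D. Sogge, {\it Weighted Strichartz estimates and global existence for semilinear wave equations}, Amer.\ J.\ Math.\ {\bf 119} (1997), 1291--1319.
\bibitem{HLY} D. He, Q. Li, H. Yin, {\it Global small data weak solutions of 2-D semilinear wave equations with scale-invariant damping, II}, arXiv:2503.19438.
\bibitem{HSZ} D. He, Y. Sun, K. Zhang, {\it Global existence for small amplitude semilinear wave equations with time-dependent scale-invariant damping}, arXiv:2501.01670.
\bibitem{Hor} L. H\"ormander, ``The analysis of linear partial differential operators III,'' Springer, 1985.
\bibitem{IS} M. Ikeda, M. Sobajima, {\it Life-span of solutions to semilinear wave equation with time-dependent critical damping for specially localized initial data}, Math.\ Ann.\ {\bf 372} (2018), 1017--1040; arXiv:1709.04406.
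\bibitem{ISW} M. Ikeda, M. Sobajima, K. Wakasa, {\it Blow-up phenomena of semilinear wave equations and their weakly coupled systems}, J.\ Differential Equations {\bf 267} (2019), 5165--5201.
\bibitem{IKTW} T. Imai, M. Kato, H. Takamura, K. Wakasa, {\it The lifespan of solutions of semilinear wave equations with the scale-invariant damping in two space dimensions}, arXiv:1910.11692.
\bibitem{John} F. John, {\it Blow-up of solutions of nonlinear wave equations in three space dimensions}, Manuscripta Math.\ {\bf 28} (1979), 235--268.
\bibitem{KS} M. Kato, M. Sakuraba, {\it Global existence and blow-up for semilinear damped wave equations in three space dimensions}, Nonlinear Anal.\ {\bf 182} (2019), 209--225.
\bibitem{KTW} M. Kato, H. Takamura, K. Wakasa, {\it The lifespan of solutions of semilinear wave equations with the scale-invariant damping in one space dimension}, arXiv:1810.03780.
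\bibitem{LST} N.A. Lai, N.M. Schiavone, H. Takamura, {\it Heat-like and wave-like lifespan estimates for solutions of semilinear damped wave equations via a Kato's type lemma}, arXiv:2003.10578.
\bibitem{LTW} N.A. Lai, H. Takamura, K. Wakasa, {\it Blow-up for semilinear wave equations with the scale invariant damping and super-Fujita exponent}, J.\ Differential Equations {\bf 263} (2017), 5377--5394.
\bibitem{LWY} Q. Li, D. Wang, H. Yin, {\it Global small data weak solutions of 2-D semilinear wave equations with scale-invariant damping, I}, arXiv:2503.18677.
\bibitem{LY1} Q. Li, H. Yin, {\it Global existence of small data solutions to 3-D semilinear Euler--Poisson--Darboux equations}, arXiv:2607.04575.
\bibitem{LY2} Q. Li, H. Yin, {\it Global existence of small data solutions to 3-D semilinear Euler--Poisson--Darboux equations, II}, arXiv:2611.33968.
\bibitem{LS} H. Lindblad, C.D. Sogge, {\it Long-time existence for small amplitude semilinear wave equations}, Amer.\ J.\ Math.\ {\bf 118} (1996), 1047--1135.
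\bibitem{NIST} F.W.J. Olver et al.\ (eds.), ``NIST handbook of mathematical functions,'' Cambridge University Press, 2010.
\bibitem{Pal} A. Palmieri, {\it An integral representation formula for the solutions of a wave equation with time-dependent damping and mass in the scale-invariant case}, Math.\ Methods Appl.\ Sci.\ {\bf 44} (2021), 13008--13039.
\bibitem{Str} R.S. Strichartz, {\it Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math.\ J.\ {\bf 44} (1977), 705--714.
\bibitem{TW} H. Takamura, K. Wakasa, {\it The sharp upper bound of the lifespan of solutions to critical semilinear wave equations in high dimensions}, J.\ Differential Equations {\bf 251} (2011), 1157--1171.
\bibitem{Tao} T. Tao, {\it Finite time blowup for high dimensional nonlinear wave systems with bounded smooth nonlinearity}, arXiv:1603.01908.
\bibitem{Tataru} D. Tataru, {\it Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation}, Trans.\ Amer.\ Math.\ Soc.\ {\bf 353} (2001), 795--807.
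\bibitem{TL1} Z. Tu, J. Lin, {\it A note on the blowup of scale invariant damping wave equation with sub-Strauss exponent}, arXiv:1709.00866.
\bibitem{TL2} Z. Tu, J. Lin, {\it Life-span of semilinear wave equations with scale-invariant damping: critical Strauss exponent case}, Differential Integral Equations {\bf 32} (2019), 249--264.
\bibitem{Wakasugi} Y. Wakasugi, {\it Critical exponent for the semilinear wave equation with scale invariant damping}, Fourier analysis, 375--390, Trends Math., Birkh\"auser/Springer, Cham, 2014.
\bibitem{YZ} B. Yordanov, Q.S. Zhang, {\it Finite time blow up for critical wave equations in high dimensions}, J.\ Funct.\ Anal.\ {\bf 231} (2006), 361--374.
\bibitem{Zhou} Y. Zhou, {\it Blow up of solutions to semilinear wave equations with critical exponent in high dimensions}, Chin.\ Ann.\ Math.\ Ser.\ B {\bf 28} (2007), 205--212.
\end{thebibliography}
\end{document}
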